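\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,esint,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\eps{\varepsilon}\def\d{\,\mathrm d}\def\en{\mathsf e}
\def\X{\mathcal X}\def\irr{\mathbf 1_{\mathrm{irr}}}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\dist}{dist}

\title{Exact periodic stripes for isotropic diffuse interface models\\ with completely monotone repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Euclidean Modica--Mortola energy in competition with a radial repulsion, in dimension $d\le3$. The symbol of the repulsion is an arbitrary completely monotone function of the squared wave number. This covers the kernels $(|\zeta|+1)^{-p}$ for all $p>0$, including the physical exponents, as well as the Garel--Doniach energy of a magnetic film and the Ohta--Kawasaki energy. For every subcritical surface tension and all sufficiently thin interfaces, we prove that the ground states are exactly one-dimensional and periodic. The threshold on the interface width does not depend on the volume, so rotational symmetry is broken in the large volume limit. The optimal period and profile are unique, and the energy excess controls the local distance from stripes.
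\end{abstract}

\section{Introduction}

Let $d\in\{1,2,3\}$ and $J,L,\eps>0$. The subject of this paper is the isotropic free energy
\begin{equation}\label{E:F}
\mathcal F_{J,L,\eps}(u)=\fint_{[0,L)^d}\Bigl[J\Bigl(\frac\eps2|\nabla u|^2+\frac1\eps W(u)\Bigr)+\frac\kappa2(1-u^2)\Bigr]\d x+\frac12\sum_{k\in\frac{2\pi}L\Z^d}m(|k|^2)|\hat u(k)|^2,
\end{equation}
where $u\in W^{1,2}_{\rm loc}(\R^d;V)$ is $[0,L)^d$-periodic and $\hat u(k)=\fint ue^{-ik\cdot x}$. The range $V$ is either $[-1,1]$ or $\R$, and $\kappa\in\R$ is arbitrary. The potential $W\in C^2(\R)$ is even, with $W(1)=0$ and $W(a)\ge c(|a|-1)^2$ for some $c>0$. We normalize it by $\int_0^1\sqrt{2W}=1$. The symbol $m$ is completely monotone and vanishes at infinity. Equivalently, for a positive measure $\mu$ on $(0,\infty)$,
\[
m(\lambda)=\int e^{-t\lambda}\d\mu(t)<\infty\qquad\text{for all }\lambda>0.
\]
If $m(0)=\infty$, the term $k=0$ is read as the constraint $\fint u=0$. The critical surface tension is
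\[
J_c=\int\sqrt{t/\pi}\d\mu(t)\in[0,\infty].
\]

Every locally integrable kernel $K$ which is a completely monotone function of $|\zeta|^2$ and vanishes at infinity has such a symbol, and then $J_c=\frac12\int|\zeta_1|K$. Examples are $(|\zeta|+1)^{-p}$ for $p>0$, $|\zeta|^{-p}$ for $0<p<d$, and the Yukawa kernel. The symbol $|k|^{-2}$ gives the Ohta--Kawasaki energy of symmetric diblock copolymers \cite{OK}. In the plane, $(1-e^{-a|k|})/|k|$ gives the Garel--Doniach energy of a magnetic film of thickness $a$ \cite{GD}, whose kernel has a dipolar tail. In these last two cases $J_c=\infty$.

A further special case is the generalized antiferromagnetic functional
\begin{equation}\label{E:DR}
J\fint_{[0,L)^d}\Bigl[3\eps|\nabla v|^2+\frac3\eps v^2(1-v)^2\Bigr]\d x-\int_{\R^d}\fint_{[0,L)^d}\frac{|v(x+\zeta)-v(x)|^2}{(|\zeta|+1)^p}\d x\d\zeta,\qquad 0\le v\le1.
\end{equation}
Daneri and Runa, building on their work with Kerschbaum \cite{DKR}, treated an anisotropic version of it.

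\begin{theorem}[\cite{DR21}, Theorem 1.2]\label{thm:DR}
Let $d\ge1$ and $p\ge d+2$, and replace the Euclidean norm by the $1$-norm in the gradient and in the kernel of \eqref{E:DR}. If $J$ is slightly below its critical value and $\eps$ is small, then for every $L$ which is a multiple of an optimal period the minimizers are one-dimensional and periodic.
\end{theorem}

The introduction of \cite{DR21} points to two further goals: the Euclidean norm, for which a continuous symmetry has to be broken, and the physical exponents $p=d+1$, $d$ and $d-2$. We reach both in dimension $d\le3$, for every subcritical $J$.

Let $C^*_\eps$ be the infimum of \eqref{E:F} over all $L$ and all functions of one variable. For $h>0$, set
\[
D_h(u,x)=\min_{|\nu|=1,\ a\in\R}\ \fint_{B_{10h}(x)}\bigl|\sgn u(z)-\sgn\sin(\pi\nu\cdot z/h+a)\bigr|\d z .
\]

\begin{theorem}\label{thm:main}
Let $d\le3$ and $0<J<J_c$. There are $\bar\eps,c>0$, depending only on $W,\kappa,m$ and $J$, with the following property. For every $\eps<\bar\eps$ there exist $h_\eps>0$ and an odd function $U_\eps$, positive on $(0,h_\eps)$ and symmetric about $h_\eps/2$, such that for all $L>0$ and all admissible $u$
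\begin{equation}\label{eq:main}
\mathcal F_{J,L,\eps}(u)\ \ge\ C^*_\eps+c\fint_{[0,L)^d}D_{h_\eps}(u,x)^2\d x .
\end{equation}
Moreover, $\mathcal F_{J,L,\eps}(u)=C^*_\eps$ if and only if $u(x)=U_\eps(\nu\cdot x+a)$ for some unit vector $\nu$ and $a\in\R$.

In particular, whenever $L=2h_\eps|n|$ with $n\in\Z^d\setminus\{0\}$, the minimizers are exactly the $[0,L)^d$-periodic functions of this form.
\end{theorem}

\begin{corollary}\label{cor}
Let $d\le3$, $p>d$ and $0<J<\int_{\R^d}|\zeta_1|(|\zeta|+1)^{-p}\d\zeta$. For $\eps<\bar\eps(d,p,J)$, the functional \eqref{E:DR} has a unique optimal one-dimensional periodic profile, up to translation. For every $L$ which is a multiple of its period, all minimizers are one-dimensional and have this profile.
\end{corollary}

For $p\le d+1$ the corollary covers all $J>0$. For $p>d+1$ its range of $J$ is optimal, because beyond it the constants $0$ and $1$ are minimizers. Estimate \eqref{eq:main} also gives information on boxes of arbitrary size: comparison with a dilation of $U_\eps$ shows that minimizers satisfy $\fint D_{h_\eps}^2=O(L^{-2})$.

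We make no claim for $d\ge4$ or for kernels which are not locally integrable. Also, unlike in Theorem \ref{thm:DR}, our $\bar\eps$ is not shown to be uniform as $J\to J_c$.

\subsection{Scientific context}

In one dimension, periodicity of diffuse interface minimizers was proved in \cite{Mu,RW} for the Coulomb kernel and in \cite{GLL} for reflection positive kernels. In higher dimensions, exact stripes near the critical coupling were obtained on the lattice for $p>2d$ in \cite{GS}. For sharp interfaces and the $1$-norm they were obtained in \cite{DR19} for $p\ge d+2$, following \cite{GR}, and in \cite{Ker} for slightly smaller $p$. The first isotropic result is \cite{DR24}, for sharp interfaces, $p\ge d+3$ and $J$ close to $J_c$. Recently Reggiani proved that stripes minimize the sharp interface Ohta--Kawasaki and Yukawa energies for all subcritical $J$, first for $d\le7$ \cite{Reg1} and then in every dimension \cite{Reg2}.

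For diffuse interfaces and $d\ge2$, the results of \cite{DKR,DR21} rely on the $1$-norm, which allows one to slice along the coordinate axes. We know of no earlier result in the literature which gives exact stripes, uniformly in the volume, for an isotropic functional of the form \eqref{E:F}. Such a result does not follow from the sharp interface one by $\Gamma$-convergence, which only shows that minimizers are close to stripes on most of the box. A strict local minimality argument does not close the gap either. Indeed, by isotropy a slow bending of the stripes costs very little, and the spectral gap of the second variation closes as $L\to\infty$. All errors must therefore be small compared with a quantity that vanishes on stripes of every orientation.

The proof has four parts:
\begin{itemize}
\item a quantitative optimality estimate for sharp stripes and a single Gaussian interaction;
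\item the construction, from a given $u$, of a smooth phase, whose gradient lines replace the coordinate slices;
\item an exact decomposition of the energy around this phase, in which the first order terms cancel;
\item the replacement of $u$ on each curved slice by a sharp transition of the same mass, with an error which is a small fraction of the energy excess.
\end{itemize}
The first part adapts the method of \cite{Reg1}, where the interaction is bounded below by a compactly supported one whose symbol agrees with it at the odd harmonics. For the Gaussian this minorant is due to Carneiro, Littmann and Vaaler \cite{CLV}; see also \cite{CL} for the use of the heat equation in such problems. The reduction of completely monotone interactions to Gaussians is familiar from universal optimality \cite{CK}. The splitting of the box according to the local distance from stripes comes from \cite{DR19,DR21}. A cancellation related to Lemma \ref{lem:area} is used in \cite{Reg2} for sharp interfaces with small nonzero mean. The main contribution of this paper lies in the last three parts. The restriction $d\le3$ comes from the first.

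\section{Notation and preliminaries}

A function of fewer variables is also a function on $\R^3$, with the same energy, so we take $d=3$. Replacing $L$ by a multiple, we may assume that $\T=\R^3/L\Z^3$ is as large as we like. Integrals without a domain are over $\T$, unless they are taken against $\mu$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\T)$. We write $P_t=e^{t\Delta}$, and $G^n_t$ for the heat kernel of $\R^n$. Thus the nonlocal term in \eqref{E:F} is $\frac1{2|\T|}\int\langle u,P_tu\rangle\d\mu$.

Let $\sgn0=1$, $I=(-\pi/2,\pi/2)$ and $U_0=\sgn\sin$. For bounded $f$ we set
\[
\delta_f(x)=\min_{|\nu|=1,\ a\in\R}\int_{B_{100}(x)}|f(z)-U_0(\nu\cdot z+a)|\d z .
\]
Constants $c,C>0$ never depend on $u$, $L$ or $\eps$. The symbol $o_\eps$ denotes a quantity which tends to zero with $\eps$, uniformly in $u$ and $L$. All statements are for sufficiently small $\eps$.

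Let $\omega(a)=\int_0^a\sqrt{2W}$ on $[-1,1]$, extended by $\pm1$ outside. Then $\omega\in C^{1,1}$. We put
\[
\tilde u=\omega(u),\qquad \bar u=\sgn u,\qquad \en(u)=\frac\eps2|\nabla u|^2+\frac1\eps W(u).
\]
The following pointwise bounds will be used throughout:
\begin{equation}\label{eq:pt}
|\nabla\tilde u|\le\en(u),\qquad |u-\bar u|^2+|\tilde u-\bar u|\le CW(u),\qquad |u-\bar u|+|1-u^2|\le C\sqrt\eps\,(1+\en(u)).
\end{equation}
Let $\Theta$ solve $\Theta'=\sqrt{2W(\Theta)}$ with $\Theta(0)=0$, and let $\Theta_z=\Theta((\cdot-z)/\eps)$. On $H^1(I)$ we use the norm $\|\varphi\|_\eps^2=\int_I(\eps\varphi'^2+\varphi^2/\eps)$, which controls $\|\varphi\|_\infty^2$. We recall two standard facts (cf.\ \cite{MM,Chen}).

\begin{lemma}\label{lem:MM}
\begin{enumerate}[(i)]
\item Let $\eps=\eps_n\to0$ and $u_n\in H^1(I)$, with $\limsup\int_I\en(u_n)\le2$ and $\int_I|\tilde u_n-\sgn s|\le1$. Then $\|u_n-\Theta_{z_n}\|_\eps\to0$ for some $z_n$ with $\limsup|z_n|\le1/2$.
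\item For $|z|\le1$ and $\varphi\in H^1(I)$,
\[
\int_I\Bigl(\eps\varphi'^2+\frac1\eps W''(\Theta_z)\varphi^2\Bigr)\ge c\|\varphi\|_\eps^2-C\Bigl(\frac1\eps\int_I\omega'(\Theta_z)\varphi\Bigr)^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:pt}, subsequences converge to a $\pm1$-valued function with at most one jump. This limit must be $\sgn(s-z)$ with $|z|\le1/2$. Choose zeros $z_n\to z$ of $u_n$, and points on either side of $z$ at which $u_n$ tends to $-1$ and $1$. Between these points, $\int(\sqrt\eps u_n'-\sqrt{2W(u_n)/\eps})^2\to0$. Hence $u_n(z_n+\eps\,\cdot)\to\Theta$ in $H^1_{\rm loc}$. This uses up all the energy, so the tails stay near the wells and are small in $\|\cdot\|_\eps$.

(ii) On $\R$, the operator $-\partial^2+W''(\Theta)$ has the positive null vector $\Theta'=\omega'(\Theta)$ and essential spectrum $[W''(1),\infty)$. This gives the inequality on $\R$. A partition of unity transfers it to $I$, since $W''(\Theta_z)\ge c$ near $\partial I$.
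\end{proof}

\section{The sharp interface problem}

The goal of this section is the following estimate.

\begin{proposition}\label{prop:sharp}
For $t>0$ let
\begin{equation}\label{eq:Jt}
J_t=\frac{\pi t}2\sum_{n\in\Z}n^2e^{-tn^2}|\hat U_0(n)|^2,\qquad c_t=\frac{2J_t}\pi+\frac12\sum_{n\in\Z}e^{-tn^2}|\hat U_0(n)|^2 .
\end{equation}
There are $a_t,C_t>0$, locally uniform in $t$ and independent of $L$, such that for all $f\in BV(\T;[-1,1])$
\[
\mathcal D_t(f):=J_t|Df|(\T)+\frac12\langle f,P_tf\rangle-c_t|\T|\ \ge\ a_t\int\delta_f^2-C_t\int(1-f^2).
\]
\end{proposition}

We start with the minorant of \cite{CLV}, together with the positivity properties that we need.

\begin{lemma}\label{lem:min}
There are continuous functions $g(x,t)\ge0$ on $[0,\pi]\times(0,\infty)$, positive for $x<\pi$, and $b(t)>0$ on $(0,\infty)$, such that $M_t(k)=2\int_0^\pi g(x,t)\cos kx\d x$ satisfies
\begin{equation}\label{eq:min}
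e^{-tk^2}-M_t(k)=4\cos^2\Bigl(\frac{\pi k}2\Bigr)\int_0^te^{-(t-r)k^2}b(r)\d r .
\end{equation}
\end{lemma}

\begin{proof}
The function $g(x,t)=\sum_{n\in\Z}(-1)^n(1+n)G^1_t(x+n\pi)$ solves the heat equation. Since $G^1_t$ is even, $g(\pi,t)=0$ and $\partial_xg(0,t)=-\partial_xg(\pi,t)=:b(t)$. Poisson summation gives $g(0,t)=\frac1\pi\sum_{n\text{ odd}}e^{-tn^2}>0$. As $t\to0$, $g-G^1_t\to0$ in $C^1([0,\pi])$. The maximum principle and Hopf's lemma give the stated signs. Two integrations by parts give $\partial_tM_t+k^2M_t=-2b(t)(1+\cos\pi k)$. Since $M_t\to1$ as $t\to0$, \eqref{eq:min} follows.
\end{proof}

Fix a smooth radial $\vartheta$ of integral one, positive in $B_{1/10}$ and zero outside. Let $\mathcal K$ be the Fourier multiplier $\cos(\pi|k|/2)\hat\vartheta(k)$. It is the convolution with a smooth function supported in $\overline B_{\pi/2+1/10}$, and $\mathcal K1=1$. Writing $Df=\nu|Df|$, we measure flatness by
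\[
\mathfrak b(x)=\int_{B_3}|f(x+z)-\sgn(\nu(x)\cdot z)|\d z .
\]

\begin{lemma}[Local rigidity]\label{lem:rig}
There are $R,C>0$ such that every $f\in BV_{\rm loc}(\R^3;[-1,1])$ satisfies $\delta_f(0)\le C\mathfrak d$, where
\[
\mathfrak d^2=\int_{B_R}\mathfrak b^2\d|Df|+\int_{B_R}\bigl(|\mathcal Kf|^2+1-f^2\bigr).
\]
\end{lemma}

\begin{proof}
We may assume that $\mathfrak d$ is small. In this proof \emph{close} means at $L^1$ distance at most $C\mathfrak d$. We use the following observation for finitely many bounded open convex sets $E$.
\begin{quote}
$(*)$ If $f$ is at $L^1(E)$ distance at least $c$ from the constants, then $|Df|(E)\ge c'$ by Poincar\'e's inequality. Hence $\mathfrak b(x')\le C\mathfrak d$ for some $x'\in E$. So $f$ is close on $B_3(x')$ to $\sgn\ell$, where $\ell$ is affine, $|\nabla\ell|=1$ and $\ell(x')=0$.
\end{quote}
This applies to $E=B_2$: if $f$ were near a constant $a$ there, both $|a|$ and $1-a^2$ would be small. After a rigid motion, $f$ is therefore close to $\sgn x_1$ on $B_3$. Call a point $x$ with $x_1\in\pi\Z$ \emph{good} if $f$ is close to $S=U_0(x_1)$ on $B_{2.9}(x)$. The origin is good. It suffices to propagate this property along a plane and from one plane to the next, since finitely many such steps cover $B_{102}$.

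\textbf{Step 1.} Let $x$ be good, and let $\bar x$ lie on the same plane with $|\bar x-x|\le1$. Apply $(*)$ to $B_{1/10}(\bar x)$. The half-space functions $\sgn\ell$ and $S$ are close on $B_1(\bar x)$, hence on $B_{2.9}(\bar x)\subset B_3(x')$. So $\bar x$ is good.

\textbf{Step 2.} Let $o=\frac\pi2e_1$, $B=B_{1.7}(o)$ and $E=B\cap\{x_1>2.5\}$. The diameter of $E$ is less than $2.9$. By Step 1, $f$ is close to $\sgn x_1$ on $B_2(o)\cap\{x_1<2.8\}$.

For $\ell$ affine with $|\nabla\ell|=1$ we have $\mathcal K\sgn\ell=\Phi(\ell)$. Here $\Phi(a)=\frac12[\Phi_0(a-\frac\pi2)+\Phi_0(a+\frac\pi2)]$ and $\Phi_0(x_1)=\vartheta*\sgn x_1$. The function $\Phi$ is nondecreasing. For $|a-\frac\pi2|<\frac1{10}$ it satisfies $\Phi'(a)>0$ and $1-\Phi(a)=\Phi(\pi-a)$.

Suppose that $f$ were near a constant on $E$. That constant would be near $1$, so $\mathcal Kf$ would be near $\Phi(x_1)$ on $B_{1/50}(o)$. This is impossible, as $\Phi(\pi/2)=1/2$. So $(*)$ applies to $E$, and $f$ is close to $\sgn\ell$ on $B_3(x')\supset E$.

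Moreover $\ell\ge0$ on $B\setminus E$. Otherwise the segment from $x'$ to a point of $B\setminus E$ where $\ell<0$ contains a point $z\in\overline E$ with $z_1=2.5$ and $\ell(z)<0$. Then $f$ would be close to both $1$ and $-1$ on half of $B_{1/10}(z)$.

Consequently $f$ is close to $\sgn x_1+\sgn\ell-1$ on $B$. Applying $\mathcal K$ gives
\[
\|\Phi(\ell)-\Phi(\pi-x_1)\|_{L^2(B_{1/50}(o))}\le C\mathfrak d .
\]
Hence the coefficients of $\ell-(\pi-x_1)$ are $O(\mathfrak d)$, and the projection of $x'$ on $\{x_1=\pi\}$ is good. The passage to $\{x_1=-\pi\}$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
In $\R^3$ the Fourier transform of $\mathbf 1_{|z|<a}/(4\pi|z|)$ is $(1-\cos a|k|)/|k|^2$. Thus $M_t(0)-M_t(|k|)=|k|^2\hat\Gamma(k)$, where
\[
\Gamma(z)=\frac{\mathbf 1_{|z|<\pi}}{2\pi|z|}\int_{|z|}^\pi g(x,t)\d x .
\]
This function is radially decreasing and belongs to $W^{1,1}$. For the moment, define $J_t=\frac12\|\partial_1\Gamma\|_{L^1}$ and $c_t=\frac12M_t(0)$. Since $\langle f,-\Delta\Gamma*f\rangle=\int\nu\cdot(\nabla\Gamma*f)\d|Df|$, we obtain
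\begin{align*}
\mathcal D_t(f)+c_t\int(1-f^2)={}&\frac{|\T|}2\sum_k\bigl(e^{-t|k|^2}-M_t(|k|)\bigr)|\hat f(k)|^2\\
&+\frac12\int\!\!\int_{B_\pi}|\nu(x)\cdot\nabla\Gamma(z)|\,|f(x+z)-\sgn(\nu(x)\cdot z)|\d z\d|Df|(x).
\end{align*}
Both terms on the right are nonnegative, and both vanish for $f=U_0(x_1)$. Hence the energy density $\mathcal D_t/|\T|$ of $U_0(\lambda x_1)$ vanishes at $\lambda=1$, together with its derivative in $\lambda$. This proves that $J_t$ and $c_t$ are given by \eqref{eq:Jt}.

By \eqref{eq:min}, $e^{-tk^2}-M_t(k)\ge c\cos^2(\pi k/2)/(1+k^2)$, so the first term is at least $c\|\mathcal Kf\|^2$. On $B_3$ we have $|\nu\cdot\nabla\Gamma|\ge c|\nu\cdot z|$, and $\int_{B_3}|\nu\cdot z|\phi\ge c(\int_{B_3}\phi)^2$ whenever $0\le\phi\le2$. So the second term is at least $c\int\mathfrak b^2\d|Df|$. Here $c$ is locally uniform in $t$. It remains to integrate Lemma \ref{lem:rig} over all centres.
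\end{proof}

\section{The one-dimensional problem}\label{sec:1d}

We first select the profile. Sharp stripes $S_h=U_0(\pi\,\cdot/h)$ have energy density
\[
\mathsf E(h)=\frac{2J}h+\frac12\int\Bigl(1-\frac2h\int_\R\dist(x,2h\Z)\,G^1_t(x)\d x\Bigr)\d\mu(t).
\]
We have $\mathsf E(0+)=\infty$ and $\liminf_{h\to\infty}\mathsf E(h)\ge m(0)/2$. If $m(0)<\infty$, then $h(\mathsf E(h)-m(0)/2)\to2(J-J_c)<0$. So $\mathsf E$ has a minimum point $h_0$. In units where $h_0=\pi$, the equation $\mathsf E'(h_0)=0$ reads $J=\int J_t\d\mu$, and then $\mathsf E(h_0)=\int c_t\d\mu$. Integrating Proposition \ref{prop:sharp} against $\mu$, we see that the translates of $S_{h_0}$ are the only periodic $\pm1$-valued functions of one variable with sharp energy density at most $\mathsf E(h_0)$.

Let $(h_\eps,U_\eps)$ minimize \eqref{E:F} among all $h\in[\frac34h_0,\frac54h_0]$ and all odd functions of one variable which are symmetric about $h/2$. Such functions have period $2h$ and zero mean, so the nonlocal term is continuous on them in $L^2$. By the Modica--Mortola theorem \cite{MM} and the previous paragraph, $h_\eps\to h_0$ and, after a change of sign, $U_\eps\to S_{h_0}$ with convergence of the energies. In particular, $U_\eps$ is stationary under dilations.

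\medskip\noindent\textbf{Normalization.} From now on we measure lengths in units of $h_\eps/\pi$ and divide the energy by $\pi J/h_\eps$. Then $J=1$ and $h_\eps=\pi$. This multiplies $\eps$ and $\kappa$, and dilates and multiplies $\mu$, by factors with positive limits. We keep the same letters, write $U$ for the profile, and denote its energy density by $C^*$. Then
\begin{equation}\label{eq:lim}
\int J_t\d\mu=1+o_\eps,\qquad\int c_t\d\mu=C^*+o_\eps,\qquad\int_I\en(U)=2+o_\eps .
\end{equation}
The measures $e^{-t/8}\mu$ are bounded and tight on $(0,\infty)$, uniformly in $\eps$, and give mass at least $c$ to a fixed compact interval. We set
\[
W_\eps(a)=\frac{W(a)}\eps+\frac\kappa2(1-a^2),\quad \en^+(u)=\frac\eps2|\nabla u|^2+W_\eps(u),\quad F_t=P_tU,\quad F=\int F_t\d\mu .
\]
Stationarity under dilations means that
\begin{equation}\label{eq:stress}
\int_I\eps U'^2=\int\pi t\sum_nn^2e^{-tn^2}|\hat U(n)|^2\d\mu .
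\end{equation}
Since $F$ is bounded, $U\in C^{1,1}$, also when $V=[-1,1]$, and almost everywhere
\begin{equation}\label{eq:EL}
\bigl(-\eps U''+W_\eps'(U)+F\bigr)(a-U)\ge0\qquad\text{for all }a\in V .
\end{equation}
The first factor vanishes outside the contact set $\{U\in\partial V\}$, and $U'=0$ on that set.

\begin{lemma}\label{lem:U}
We have $\|U-\Theta_0\|_\eps=o_\eps$. For $0\le s\le\pi/2$,
\[
|U-1|+\eps|U'|\le C\eps+Ce^{-cs/\eps},\qquad U\ge c\min\{1,s/\eps\}.
\]
For $1/4\le s\le\pi/2$, moreover, $|U'|\le C\eps$ and $|U''|\le C$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem:MM}(i) and $U(0)=0$. In particular $|U|+|F|\le C$, and $U$ is near $1$ on $[M\eps,\pi-M\eps]$ for large fixed $M$. On this interval $\eps^2|U-1|''\ge c|U-1|-C\eps$ wherever $U\ne1$. The maximum principle gives the bound on $|U-1|$. The equation gives the same bound for $\eps^2|U''|$, and interpolation gives it for $\eps|U'|$. Hence $U(\eps\,\cdot)\to\Theta$ in $C^1_{\rm loc}$, which gives the lower bound.

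It follows that $\int_I|U'|\le C$ and that $|F'|\le C$ on $[\frac18,\pi-\frac18]$. Outside the contact set,
\[
-\eps^2U'''+(W''(U)-\eps\kappa)U'=-\eps F' .
\]
By the maximum principle, $|U'|\le C\eps$ on $[\frac16,\pi-\frac16]$. Hence $|U'''|\le C/\eps$ there, outside the contact set. On components of the non-contact set which are longer than $\eps$, interpolation gives $|U''|\le C$. On shorter components $U'$ vanishes at both ends, so $U''$ vanishes somewhere and the same bound holds.
\end{proof}

We record some consequences. We have $\|U-U_0\|_{L^1(I)}\le C\eps$. Integration by parts gives
\begin{equation}\label{eq:weak}
\Bigl|\int_IU'(s-a)\phi(s)\d s-2\phi(a)\Bigr|\le C\sqrt\eps\,\|\phi\|_{H^1(I)}\qquad\text{for }|a|\le1 .
\end{equation}
Since $U$ has bounded variation and only odd harmonics, for $k\le2$
\begin{equation}\label{eq:Ft}
t^{k/2}\|F_t^{(k)}\|_\infty+\|F_t'\|_{L^1(I)}+t^{3/4}\|F_t\|_{H^2(I)}\le Ce^{-t/2}.
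\end{equation}
The same bounds hold for $F_t^0=P_tU_0$. Finally,
\begin{equation}\label{eq:FF}
\|F_t-F_t^0\|_{H^2(I)}\le C\min\{t^{-3/4},\eps t^{-5/4}\}\le C\eps^{1/4}t^{-7/8},
\end{equation}
and $F_t-F_t^0\to0$ in every $C^k$, locally uniformly in $t>0$.

\section{Decomposition of the functional}

From now on $u$ is a fixed function of finite energy, and $\delta=\delta_{\bar u}$. In this section we build curved slices adapted to $u$ and rewrite the energy on them. The result is Lemma \ref{lem:dec}.

The function $\delta$ is Lipschitz with a universal constant. By Vitali's covering lemma, for $r,\lambda>0$,
\begin{equation}\label{eq:vol}
\bigl|\{x:\dist(x,\{\delta\ge\lambda\})\le r\}\bigr|\le C(r,\lambda)\int\delta^2 .
\end{equation}
A \emph{phase} is a smooth function $\psi$ defined locally, up to the substitutions $\psi\mapsto\psi+2\pi$ and $\psi\mapsto\pi-\psi$. For a phase, the functions $s=\arcsin\sin\psi$, $U(\psi)=U(s)$ and $F_t(\psi)=F_t(s)$ are single valued. In the next lemma, $\delta_1>0$ is any sufficiently small constant.

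\begin{lemma}\label{lem:phase}
There is a phase $\psi$ on $\bigcup_{\delta(x)<\delta_1}B_{80}(x)\subset\T$ with $|\nabla\psi|=1$ on $\{|s|\le3/2\}$ and the following property. If $\delta(x)<\delta_1$, then for some affine $\ell$ with $|\nabla\ell|=1$, and with $C$ universal,
\[
\|\psi-\ell\|_{C^5(B_{80}(x))}+\|\bar u-\sgn s\|_{L^1(B_{80}(x))}\le C\delta(x).
\]
\end{lemma}

\begin{proof}
By the Paley--Wiener theorem, $\cos(\pi|k|/2)\hat\vartheta(k)/(1-|k|^2)$ is the Fourier transform of a function in $C^\infty_c(B_2)$. A multiple $\vartheta_1$ of this function satisfies $\vartheta_1*U_0(\ell)=\sin\ell$ for all $\ell$ as above. Thus, for the $\ell$ which attains $\delta(x)$, the function $\vartheta_1*\bar u$ is within $C\delta(x)$ of $\sin\ell$ in $C^{10}(B_{90}(x))$.

The $2$-jets $(\sin a,\ \nu\cos a,\ -\nu\otimes\nu\sin a)$ form a compact smooth manifold. It is covered by $(a,\nu)\in\R\times\mathbb S^2$, with the identifications $(a,\nu)\sim(a+2\pi,\nu)\sim(\pi-a,-\nu)$. Projecting the $2$-jet of $\vartheta_1*\bar u$ to its nearest point on this manifold defines a phase $\psi_0=a$. It is within $C\delta(x)$ of $\ell$ in $C^8$.

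Take the branch with $|\psi_0|\le\pi/2$. Where $|\psi_0|\le1.52$, replace it by the signed distance from $\{\psi_0=0\}$. Where $|\psi_0|\ge1.55$, keep it. In between, interpolate with a fixed even cutoff function of $\psi_0$.
\end{proof}

Let $O=\{\delta\ge\delta_1\}$, and define the surfaces
\[
\Sigma=\{s=0,\ \dist(\cdot,O)>10\},\qquad\Sigma'=\{s=0,\ \dist(\cdot,O)>15\}.
\]
The \emph{slice} through $y\in\Sigma$ is the gradient line of $s$, parametrized by $s\in I$. Let $\Omega$ be the union of the slices, with coordinates $(y,s)$, and let $\bar\delta(y)=\min_{\overline B_1(y)}\delta$. Up to a null set, $\Omega$ contains all points at distance more than $12$ from $O$. By \eqref{eq:vol},
\begin{equation}\label{eq:bad}
|\Omega^c|+|\Sigma\setminus\Sigma'|+\int_\Sigma\bar\delta^2\le C\int\delta^2,
\end{equation}
where $|\cdot|$ denotes area for subsets of $\Sigma$.

Put $q=|\nabla\psi|$, and let $w(y,s)\d y$ be the area element of the level set of $s$. The volume element is $j\d y\d s$, with $j=w/q$. We have $w(y,0)=1$ and
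\begin{equation}\label{eq:coord}
\|w(y,\cdot)-1\|_{C^2}+\|q(y,\cdot)-1\|_{C^2}\le C\bar\delta(y),\qquad|\nabla u|^2=q^2|\partial_su|^2+(1+O(\bar\delta))|\nabla_yu|^2 .
\end{equation}
Although $w-1$ is of first order in $\delta$, its even part is of second order on average.

\begin{lemma}\label{lem:area}
Let $\mathcal P(s)$ be the even part of $s\mapsto\int_\Sigma\frac12(1+q^2)j\d y-|\Sigma|$. Then $|\mathcal P(s)|\le Cs^2\int\delta^2$.
\end{lemma}

\begin{proof}
Since $\mathcal P(0)=\mathcal P'(0)=0$, it suffices to bound the second derivative. We have $\frac12(1+q^2)j=w+\frac12(1-q)^2j$, and the last term is $O(\bar\delta^2)$ in $C^2(I)$. The level sets move with normal speed $1/q$. Let $\mathsf h$, $\mathrm{II}$ and $\Delta_s$ be their mean curvature, second fundamental form and Laplace--Beltrami operator. Then $\partial_sw=\mathsf hw/q$ and $\partial_s\mathsf h=-\Delta_s(1/q)-|\mathrm{II}|^2/q$. Therefore
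\[
\partial_s^2w=-w\,\Delta_s(1/q)+O(\bar\delta^2).
\]
Insert a cutoff which passes from $0$ to $1$ as $\dist(\cdot,O)$ goes from $13$ to $14$, and integrate by parts on the level set. Apart from $O(\int_\Sigma\bar\delta^2)$, only bounded terms within distance $14$ of $O$ remain. We conclude by \eqref{eq:vol} and \eqref{eq:bad}.
\end{proof}

To almost every slice we attach its normal energy, its tangential energy, the position of its interface, and its distance from a step:
\begin{gather*}
N=\int_I\Bigl(\frac\eps2|\partial_su|^2+\frac{W(u)}\eps\Bigr)\d s,\qquad T=\int_I\frac\eps2|\nabla_yu|^2\d s,\\
\zeta=-\frac12\int_I\tilde u\d s,\qquad H=\int_I|\tilde u-\sgn s|\d s .
\end{gather*}
Then $2|\zeta|\le H\le2\pi$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:grad}
\max\{2|\nabla\zeta|,|\nabla H|\}\le\int_I|\nabla_y\tilde u|\d s\le2\Bigl(T\int_I\frac{W(u)}\eps\d s\Bigr)^{1/2}.
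\end{equation}

\begin{definition}\label{def:reg}
Let $\gamma>0$ be a small constant, $U_\zeta=U(\cdot-\zeta)$ and $Y=\|u(y,\cdot)-U_\zeta\|_\eps^2$. A slice is \emph{regular} if $|\zeta|\le1$ and $Y\le\gamma$, and \emph{irregular} otherwise. We denote by $\irr$ the indicator of the irregular slices. We set $\varphi=u-U_\zeta(s)$ on regular slices and $\varphi=0$ elsewhere. The \emph{excess} of a slice and the \emph{total excess} are
\[
X=\begin{cases}\zeta^2+Y+T&\text{if the slice is regular,}\\1+N+T&\text{otherwise,}\end{cases}\qquad\X=\int\delta^2+\int_\Sigma X+\int_{\Omega^c}\en(u).
\]
\end{definition}

The constants $\gamma$ and $\delta_1$ are fixed, in this order, in the proof of Lemma \ref{lem:slice}.

We turn to the nonlocal term. Let $\chi$ be a cutoff, bounded in $C^2$, which equals $0$ within distance $1$ of $O$ and $1$ beyond distance $2$. Set
\[
v_r=\chi F_r(\psi),\qquad\xi=u-v_0,\qquad\rho_r=(\Delta-\partial_r)v_r,\qquad z_r=P_ru-v_r=P_r\xi+\int_0^rP_{r-r'}\rho_{r'}\d r' .
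\]
With $\tau=t/2$ and $\dot v_r=\partial_rv_r$, define
\begin{gather*}
R_t=\frac12\|z_\tau\|^2+\int_0^\tau\langle z_{\tau-r},\rho_{\tau+r}\rangle\d r,\qquad A_t=2\int_0^\tau F'_{\tau-r}F'_{\tau+r}\d r,\\
\lambda_t=-\frac12v_\tau^2-\int_0^\tau\bigl(\nabla v_{\tau-r}\cdot\nabla v_{\tau+r}+v_{\tau-r}\dot v_{\tau+r}\bigr)\d r .
\end{gather*}
By \eqref{eq:Ft}, $|v_t|+|\lambda_t|+|A_t|\le Ce^{-t/8}$. The local and nonlocal parts of the energy are
\begin{align}
\mathcal E(y)&=\int_I\bigl[\en^+(u)-\en^+(U(\psi))+\varphi F\bigr]j\d s,\qquad
\mathcal L=\int_\Sigma\mathcal E+\int_{\Omega^c}\en^+(u)+\int_I\eps U'^2\mathcal P,\label{eq:L}\\
\mathcal N_t&=\int_\Omega(\xi-\varphi)F_t(s)+R_t-\int_IA_t\mathcal P+\int_{\Omega^c}(uv_t+\lambda_t).\label{eq:N}
\end{align}
Given $f\in BV(\T;[-1,1])$, a superscript $0$ denotes the same nonlocal objects with $(u,U,\varphi)$ replaced by $(f,U_0,0)$. The phase, the cutoff and the slices stay those of $u$. We also put $\mathcal L^0=|Df|(\T)-2|\Sigma|$.

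\begin{lemma}\label{lem:dec}
The energy gap $\mathcal G=|\T|(\mathcal F_{1,L,\eps}(u)-C^*)$ and the sharp deficit satisfy
\[
\mathcal G=\mathcal L+\int\mathcal N_t\d\mu-C^*|\Omega^c|,\qquad\mathcal D_t(f)=J_t\mathcal L^0+\mathcal N^0_t-c_t|\Omega^c| .
\]
\end{lemma}

\begin{proof}
We have $\frac12\langle u,P_tu\rangle=\frac12\|z_\tau\|^2+\langle P_\tau u,v_\tau\rangle-\frac12\|v_\tau\|^2$ and
\[
\partial_r\langle P_{\tau-r}u,v_{\tau+r}\rangle=-\langle v_{\tau-r}+z_{\tau-r},\rho_{\tau+r}\rangle .
\]
Integrating over $0<r<\tau$ gives
\begin{equation}\label{eq:id}
\tfrac12\langle u,P_tu\rangle=\int(uv_t+\lambda_t)+R_t .
\end{equation}
On $\Omega$ we have $UF_t+\lambda_t=\Lambda_t-\frac12(1+q^2)A_t$, where
\[
\Lambda_t=UF_t-\tfrac12F_\tau^2+\int_0^\tau\bigl(F'_{\tau-r}F'_{\tau+r}-F_{\tau-r}F''_{\tau+r}\bigr)\d r .
\]
The $s$-derivative of the integrand is $-\partial_r(F_{\tau-r}F'_{\tau+r})$. Hence $\Lambda_t'=U'F_t$. By \eqref{eq:EL}, the function $W_\eps(U)+\int\Lambda_t\d\mu-\frac\eps2U'^2$ is then a constant $\Lambda$. So on $\Omega$
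\[
\en^+(U(\psi))+\int(UF_t+\lambda_t)\d\mu=\Lambda+\frac{1+q^2}2\Bigl(\eps U'^2-\int A_t\d\mu\Bigr).
\]
The last bracket is even, and its integral over $I$ vanishes by \eqref{eq:stress}. Taking $u=U(x_1)$, $\psi=x_1$ and $\chi=1$ in \eqref{eq:id}, we see that $\Lambda=C^*$. In general, the integral of the right-hand side over $\Omega$ is therefore $C^*|\Omega|+\int_I(\eps U'^2-\int A_t\d\mu)\mathcal P$. Together with \eqref{eq:id}, this is the first identity.

For $U_0$ we have $U_0'F^0_t=0$, so $\Lambda^0_t$ is constant. By \eqref{eq:Jt}, $\int_IA^0_t=2J_t$ and $\Lambda^0_t=c_t$. The second identity follows in the same way.
\end{proof}

\section{Preliminary lemmas}

This section bounds the terms of Lemma \ref{lem:dec} by the excess. On a regular slice, Lemma \ref{lem:U} and the smallness of $\gamma$ give
\begin{equation}\label{eq:reg}
\begin{gathered}
\|\varphi\|_\infty\le C\sqrt Y,\qquad\|\varphi\|_{L^2(I)}\le\sqrt{\eps Y},\qquad\int_I|\bar u-\sgn(s-\zeta)|\d s\le C\eps\sqrt Y,\\
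N\le C,\qquad\int_I\frac{W(u)}\eps\d s\le1+o_\eps+C\sqrt Y .
\end{gathered}
\end{equation}
Let $\alpha(x)=\sqrt{1+x^2}-1$, which is comparable to $\min\{|x|,x^2\}$. By \eqref{eq:coord}, the area element $\mathfrak a(y)$ of the graph $y\mapsto(y,\zeta(y))$ satisfies
\begin{equation}\label{eq:graph}
\mathfrak a\le w(y,\zeta)+(1+C\bar\delta)\,\alpha(|\nabla\zeta|).
\end{equation}
The first lemma compares the energy of a slice with its excess and with this area.

\begin{lemma}\label{lem:slice}
On almost every slice, and for every $\theta\in(0,1)$,
\begin{align}
\mathcal E&=\int_I\en(u)j\d s-2+o_\eps(1+X),\label{eq:s1}\\
\mathcal E&\ge cX-C\bigl(\bar\delta^2+\zeta^2+H\irr\bigr),\label{eq:s2}\\
\mathcal E&\ge2(\mathfrak a-1)-C\Bigl(\sqrt\theta+\frac{\bar\delta+o_\eps}\theta\Bigr)(X+\bar\delta^2)-CH\irr .\label{eq:s3}
\end{align}
\end{lemma}

\begin{proof}
The function $n=\frac\eps2U'^2+W_\eps(U)$ is $\pi$-periodic and bounded in $L^1(I)$. It converges weakly on $I$ to twice the Dirac mass at $0$, and it tends to zero uniformly at distance at least $1/4$ from $\pi\Z$. Together with \eqref{eq:pt} and \eqref{eq:reg}, this gives \eqref{eq:s1}.

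\textbf{Step 1.} We claim that on a regular slice
\begin{equation}\label{eq:s4}
\mathcal E\ge2(w(y,\zeta)-1)+cY+(1-C\bar\delta)T-o_\eps(X+\bar\delta^2).
\end{equation}
The tangential gradient gives the term in $T$. We expand the remaining terms in powers of $\varphi$.

\emph{Order zero.} Where $q\ne1$, Lemma \ref{lem:U} gives $|U_\zeta'|\le C\eps$ and $|U_\zeta'^2-U'^2|\le C\eps|\zeta|$. So, up to $o_\eps\bar\delta|\zeta|$, the term of order zero is
\[
\int_I[n(s-\zeta)-n(s)]j\d s=\int_0^\zeta\Bigl(\int_In(s-a)\,\partial_sj\d s-n(\tfrac\pi2-a)\,[j]_{-\pi/2}^{\pi/2}\Bigr)\d a=2(w(y,\zeta)-1)+o_\eps\bar\delta|\zeta| .
\]

\emph{Order one.} Up to $o_\eps\bar\delta\sqrt Y$, this term is $\int_I[\eps U_\zeta'\partial_s\varphi+W_\eps'(U_\zeta)\varphi+F\varphi]j\d s$. By \eqref{eq:EL} with $a=u$, it is at least
\[
\int_I(F-F(\cdot-\zeta))\varphi j\d s-\int_I\eps U_\zeta'\varphi\,\partial_sj\d s+[\eps U_\zeta'\varphi j]_{-\pi/2}^{\pi/2}.
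\]
By \eqref{eq:Ft} and \eqref{eq:reg}, the first of these is bounded by
\[
C|\zeta|\sqrt Y\int\min\{1,\sqrt{\eps/t}\}e^{-t/2}\d\mu=o_\eps X .
\]
The second is $O(\eps\bar\delta\sqrt Y)$. The third is $O(\eps|\zeta|\sqrt Y)$, because $U'(\pm\pi/2)=0$ and $|U''|\le C$ away from $\pi\Z$.

\emph{Remainder.} By definition $\int_I\omega(u)=-2\zeta$, while
\[
\int_I\omega(U_\zeta)=-2\int_0^\zeta\omega(U(\tfrac\pi2-a))\d a=-2\zeta+O(\eps^2|\zeta|).
\]
Since $\omega'$ is Lipschitz, $|\frac1\eps\int_I\omega'(\Theta_\zeta)\varphi|\le CY+C\eps|\zeta|+o_\eps\sqrt Y$. The Taylor remainder differs from half the quadratic form in Lemma \ref{lem:MM}(ii) by an arbitrarily small multiple of $Y$, if $\gamma$, $\delta_1$ and $\eps$ are small. So it is at least $cY-o_\eps\zeta^2$. This fixes $\gamma$ and proves \eqref{eq:s4}. Estimate \eqref{eq:s2} on regular slices follows.

\textbf{Step 2.} An irregular slice with $H\le1$ has $N\ge2+c(\gamma)$. Otherwise Lemma \ref{lem:MM}(i) would give irregular slices with $\eps\to0$ and $\|u-\Theta_z\|_\eps\to0$. For these,
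\[
|\zeta-z|\le C\int_I\bigl((1-|\Theta_z|)|u-\Theta_z|+|u-\Theta_z|^2\bigr)+o(\eps)=o(\eps).
\]
Hence $Y\to0$ and eventually $|\zeta|\le1$, a contradiction. Now $\int_I\en(u)j\ge(1-C\bar\delta)(N+T)$. We fix $\delta_1$ small compared with $c(\gamma)$. Then \eqref{eq:s1} gives \eqref{eq:s2} on these slices. If $H>1$, \eqref{eq:s2} on irregular slices is immediate from \eqref{eq:s1}.

\textbf{Step 3.} If $X\le\theta$, the slice is regular. By \eqref{eq:grad} and \eqref{eq:reg}, $2\alpha(|\nabla\zeta|)\le|\nabla\zeta|^2\le(1+o_\eps+C\sqrt\theta)T$. So \eqref{eq:s3} follows from \eqref{eq:s4} and \eqref{eq:graph}.

If $X>\theta$, we use Jensen's inequality, as in Steiner symmetrization:
\[
N+T\ge\int_I\sqrt{|\partial_s\tilde u|^2+|\nabla_y\tilde u|^2}\d s\ge2\sqrt{1+|\nabla\zeta|^2}-\Bigl(2-\int_I|\partial_s\tilde u|\d s\Bigr)_+ .
\]
If the slice is regular or $H\le1$, then $u$ takes each sign on a set of measure at least $1/2$. By \eqref{eq:pt}, the last term is then at most $C\eps N$. Otherwise it is at most $2H\irr$. Since $1+N+T\le CX/\theta$, \eqref{eq:s3} follows from \eqref{eq:s1} and \eqref{eq:graph}.
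\end{proof}

The next lemma shows that $\zeta^2$ and $H\irr$ are of lower order.

\begin{lemma}\label{lem:int}
For $0<r\le1$,
\begin{equation}\label{eq:diff}
\int_{\Sigma'}\fint_{\Sigma\cap B_r(y)}\alpha\Bigl(\frac{\zeta(y)-\zeta(y')}r\Bigr)\d y'\d y\le C\X .
\end{equation}
Moreover, for every $\eta>0$ and all $\delta_0,\eps$ small depending on $\eta$,
\begin{equation}\label{eq:int}
\int_\Sigma(\zeta^2+H\irr)\le\eta\X+C(\eta)\int\delta^2,\qquad\int_{\Sigma'\cap\{\bar\delta\le\delta_0\}}H\irr\le\eta\X .
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta\in(0,1)$, and let $Z$ be either $\zeta$ or $(H-\beta)_+$. By \eqref{eq:grad}, $|\nabla Z|^2\le CX$ on regular slices and $|\nabla Z|\le CX$ on irregular ones. Thus $\alpha(|\nabla Z|)\le CX$. Locally $\Sigma$ is an almost flat graph. Jensen's inequality along segments therefore gives \eqref{eq:diff}, for both choices of $Z$. For bounded $x$ we have $x^2\le Cr\alpha(x/r)$. Hence, for $E\subset\Sigma'$,
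\begin{equation}\label{eq:nash}
\int_EZ^2\le Cr\X+2\int_E\Bigl(\fint_{\Sigma\cap B_r(y)}|Z|\Bigr)^2\d y .
\end{equation}
Let $\mathfrak m(y)=\int_I|\bar u-\sgn s|\d s$. By Lemma \ref{lem:phase}, $\fint_{\Sigma\cap B_r(y)}\mathfrak m\le C(r)\bar\delta(y)$. For $\eps$ small depending on $\beta$, \eqref{eq:pt}, \eqref{eq:reg} and the boundedness of $Z$ give $|Z|\le\mathfrak m+C\sqrt{\eps X}$. With \eqref{eq:bad}, we obtain
\[
\int_\Sigma Z^2\le C(r+\eps)\X+C(r)\int\delta^2 .
\]
Since $H\irr\le2\beta X+(H-\beta)_+^2/\beta$, the first bound in \eqref{eq:int} follows by choosing first $\beta$ and then $r$.

Now let $Z=(H-\beta)_+$. On a regular slice, $Z>0$ forces $|\zeta|\ge\beta/4$. So $Z\le C(\beta)X$ on all slices. If $\bar\delta(y)\le\delta_0$, the averages over $\Sigma\cap B_r(y)$ satisfy
\[
\Bigl(\fint Z\Bigr)^2\le2\Bigl(\fint\min\{Z,\mathfrak m\}\Bigr)^2+C\eps\fint X\le\bigl(C(r,\beta)\delta_0+C\eps\bigr)\fint X .
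\]
Inserting this in \eqref{eq:nash} gives the second bound.
\end{proof}

Finally we estimate the nonlocal terms. The uniformity as $t\to0$ in \eqref{eq:n1} is what allows an arbitrary completely monotone symbol.

\begin{lemma}\label{lem:nonloc}
For all $r,t>0$,
\begin{gather}
\|\rho_r\|\le Cr^{-3/4}e^{-r/2}\|\delta\|,\qquad\|P_r\xi\|+\|z_r\|\le C(1+r^{-1/4})\sqrt\X,\label{eq:n0}\\
\mathcal N_t\ge-Ce^{-t/8}\X .\label{eq:n1}
\end{gather}
For $t\ge t_0>0$,
\begin{equation}\label{eq:n2}
\mathcal N_t\ge-C(t_0)e^{-t/8}\Bigl(\int_\Sigma(\zeta^2+H\irr)+\|\delta\|\sqrt\X+o_\eps\X\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} On $\Omega$ we have $\rho_r=F_r'\Delta\psi+F_r''(q^2-1)$. On the rest of the support of $\chi$ we have $|\rho_r|\le C(|F_r|+|F_r'|+|F_r''|)(\psi)$. So $\|\rho_r\|\le C\|F_r\|_{H^2(I)}\|\delta\|$, by \eqref{eq:vol} and \eqref{eq:bad}. This gives the first bound in \eqref{eq:n0}, and also
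\begin{equation}\label{eq:zr}
\|z_r-P_r\xi\|\le C\min\{1,r^{1/4}\}\|\delta\| .
\end{equation}

Let $E\subset\Sigma'$ be the set of points whose slice is regular, so that $|\Sigma\setminus E|\le C\X$. For $y\in E$ define, on $\R$, the functions $\xi_y=U_{\zeta(y)}-U$ and $\xi^1_y=\xi_y\mathbf 1_{|s|<3/2}$. Set $\xi^1_y=0$ for $y\notin E$. We split $\xi=\xi_1+\xi_2+\xi_3$. Here $\xi_1(y,s)=\xi^1_y(s)$, the function $\xi_2$ is the rest of $\xi$ on the slices over $E$, and $\xi_3$ is the part of $\xi$ outside these slices. Then
\begin{equation}\label{eq:split}
|\xi_1|\le C,\qquad\int_I|\xi_1|\d s\le C|\zeta|,\qquad|\xi_2|\le C\sqrt X,\qquad\int(|\xi_3|+|\xi_3|^2)\le C\X .
\end{equation}
The one-dimensional Agmon inequality on the slices gives $|\langle\xi_1,\phi\rangle|\le C\sqrt\X\,\|\phi\|^{1/2}\|\phi\|_{H^1}^{1/2}$. By duality and \eqref{eq:zr}, the second bound in \eqref{eq:n0} follows.

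\textbf{Step 2.} Dropping $\|z_\tau\|^2$ and using \eqref{eq:n0}, we get $R_t\ge-Ce^{-t/8}\|\delta\|\sqrt\X$. The last two terms of \eqref{eq:N} are bounded by $Ce^{-t/8}(\|\delta\|^2+o_\eps\X)$, for all $t$. In the first term of \eqref{eq:N}, an irregular slice contributes at most $Ce^{-t/2}(H+o_\eps X)$ in absolute value. A regular slice contributes $-\int_0^\zeta Q_t(a)\d a$, where
\begin{equation}\label{eq:Q}
\begin{split}
Q_t(a)&=\int_IU'(s-a)F_t(s)j\d s\\
&=\int_IU'(s)[F_t(s+a)-F_t(s)]\d s+\int_IU'(s-a)F_t(s)(j-1)\d s .
\end{split}
\end{equation}
Here we used that $U'(\cdot-a)F_t$ is $\pi$-periodic and that $U'F_t$ is odd. Thus $|Q_t(a)|\le Ce^{-t/2}(t^{-1/2}|a|+\bar\delta)$. This proves \eqref{eq:n2}, and hence \eqref{eq:n1} for $t\ge1$.

\textbf{Step 3.} Let $t\le1$. By \eqref{eq:n0} and \eqref{eq:zr}, $R_t=\frac12\langle\xi,P_t\xi\rangle+O(\X)$. Since $P_t$ is a positive operator,
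\begin{equation}\label{eq:small}
\mathcal N_t\ge\int_E\int_I\xi_yF_t\d s\d y+\tfrac12\langle\xi_1,P_t\xi_1\rangle+\langle P_t\xi_1,\xi_2+\xi_3\rangle-C\X .
\end{equation}
Let $x=(y,s)$ and $x'=(y',s')$, with $y,y'\in E$ and $|s'|<3/2$. If $|y-y'|\ge1$, then $|x-x'|\ge1/20$, and so $G^3_t(x-x')\le Ce^{-|y-y'|}$. If $|y-y'|<1$, then $|x-x'|^2=(1+O(\bar\delta(y)))(|y-y'|^2+|s-s'|^2)$, and so
\[
\bigl|G^3_t(x-x')j(x)j(x')-G^2_t(|y-y'|)G^1_t(s-s')\bigr|\le C\bar\delta(y)\,G^2_{2t}(|y-y'|)G^1_{2t}(s-s').
\]
By \eqref{eq:split} and Schur's test on $\Sigma$, these bounds give $|\langle P_t\xi_1,\xi_2\rangle|\le C\X$. Also $|\langle P_t\xi_1,\xi_3\rangle|\le C\X$, since $|P_t\xi_1|\le C$. Write $[\phi,\phi']=\int_\R\phi\,(G^1_t*\phi')$ and $[\phi]=[\phi,\phi]$. The same bounds give
\[
\langle\xi_1,P_t\xi_1\rangle=\frac12\iint_{\substack{y,y'\in\Sigma\\|y-y'|<1}}G^2_t(|y-y'|)\Bigl([\xi^1_y]+[\xi^1_{y'}]-[\xi^1_y-\xi^1_{y'}]\Bigr)\d y\d y'+O(\X).
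\]
For bounded $\phi$ we have $[\phi]\le C\min\{\|\phi\|_{L^1},t^{-1/2}\|\phi\|_{L^1}^2\}$. Hence $[\xi^1_y-\xi^1_{y'}]$ is at most $C\alpha((\zeta(y)-\zeta(y'))/\sqrt t)$ if $y,y'\in E$, and at most $C$ otherwise. By \eqref{eq:diff} on dyadic annuli, its total contribution is $O(\X)$. Moreover $\int_{\Sigma\cap B_1(y)}G^2_t(|y-y'|)\d y'=1-e^{-1/(4t)}+O(\bar\delta)$ for $y\in E$. Therefore
\[
\langle\xi_1,P_t\xi_1\rangle=\int_E[\xi^1_y]\d y+O(\X).
\]
We have $|\xi_y|\le C|\zeta|$ for $\frac32\le|s|\le\pi-\frac32$, and $\|\xi_y\|_{L^1(I)}\le C|\zeta|$. So $[\xi^1_y]=\int_I\xi_yP_t\xi_y+O(\zeta^2)$. Finally, by translation invariance,
\[
\int_I\bigl(\xi_yF_t+\tfrac12\xi_yP_t\xi_y\bigr)=\frac12\int_I\bigl(U_\zeta P_tU_\zeta-UP_tU\bigr)=0 .
\]
Thus \eqref{eq:small} gives \eqref{eq:n1}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

The theorem follows from two propositions. The first is an inequality of Caccioppoli type.

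\begin{proposition}\label{prop:A}
We have $\mathcal L\ge-C\X$ and $\mathcal G\ge c\X-C\int\delta^2$.
\end{proposition}

\begin{proof}
By \eqref{eq:s2}, \eqref{eq:pt}, \eqref{eq:bad} and Lemma \ref{lem:area},
\[
\mathcal L\ge c\X-C\int\delta^2-C\int_\Sigma(\zeta^2+H\irr).
\]
This gives the first claim. Choose $t_0$ so small that, by \eqref{eq:n1}, the times $t<t_0$ contribute at least $-c\X/4$ to $\mathcal G$. For $t\ge t_0$ use \eqref{eq:n2}. The first bound in \eqref{eq:int} and Young's inequality absorb the remaining terms.
\end{proof}

The second proposition replaces $u$ by an essentially sharp competitor. Its errors are small multiples of $\X$, however small $\X/|\T|$ may be.

\begin{proposition}\label{prop:B}
Let $\eta,t_0\in(0,1)$, and let $\eps$ be small depending on them. Then there is $f\in BV(\T;[-1,1])$ such that
\begin{gather}
\mathcal L^0\le\mathcal L+\eta\X,\label{eq:B1}\\
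|\mathcal N_t-\mathcal N_t^0|\le\eta\X\qquad\text{for }t_0\le t\le1/t_0,\label{eq:B2}\\
\int(1-f^2)\le\eta\X,\qquad\int\delta^2\le2\int\delta_f^2+\eta\X .\label{eq:B3}
\end{gather}
\end{proposition}

\begin{proof}
We choose three parameters, in this order:
\begin{itemize}
\item $\theta\in(0,1)$, small depending on $\eta$ and $t_0$;
\item $\delta_0\in(0,\delta_1)$, small depending also on $\theta$;
\item $\eps$, small depending also on $\delta_0$.
\end{itemize}
We write $o(1)$ for a quantity which this procedure makes arbitrarily small. Define
\[
\chi_0=\min\bigl\{1,\theta\bigl(\dist(\cdot,\{\delta\ge\delta_0\})-20\bigr)_+\bigr\},\qquad\sigma=\sgn(s-\zeta(y)),\qquad f=\chi_0\sigma+(1-\chi_0)\tilde u .
\]
Up to a null set, $\{\chi_0>0\}\subset\Omega$. The slices which meet this set have base point in $\Sigma'\cap\{\bar\delta\le\delta_0\}$. Call a slice \emph{inner} if $\chi_0\equiv1$ on it. By \eqref{eq:vol}, the complement of the union of the inner slices has volume at most $C(\theta,\delta_0)\X$, and so does its unit neighbourhood. In particular, an additive error $o_\eps$ on each slice which is not inner sums to $o(1)\X$.

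Let $\Omega_1$ be the union of the slices which are both inner and regular. We claim that
\begin{equation}\label{eq:out}
\int_{\Omega_1^c}\Bigl(|u-\bar u|+|u-\bar u|^2+|\tilde u-\bar u|+|v_0-v_0^0|+|\varphi|+|\sigma-\bar u|\mathbf 1_{\chi_0>0}+|f-\bar u|\Bigr)=o(1)\X .
\end{equation}
Indeed $\int_{\Omega_1^c}(1+\en(u))\le C(\theta,\delta_0)\X$, so \eqref{eq:pt} handles the first three terms. The next two follow from $\|U-U_0\|_{L^1(I)}\le C\eps$ and \eqref{eq:reg}. For the sixth, we use \eqref{eq:reg} on regular slices. On irregular slices we use $\int_I|\sigma-\tilde u|\le2H$ and the second bound in \eqref{eq:int}. The last term is bounded by the third and the sixth.

\textbf{Step 1: proof of \eqref{eq:B3}.} The function $1-f^2$ vanishes on $\Omega_1$ and is at most $2|f-\bar u|$ elsewhere. Next, $\delta(x)\le\delta_f(x)+\|f-\bar u\|_{L^1(B_{100}(x))}$. On a slice of $\Omega_1$ we have $\int_I|f-\bar u|\le C\eps\sqrt Y$. So \eqref{eq:B3} follows from \eqref{eq:out} and the Cauchy--Schwarz inequality.

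\textbf{Step 2: proof of \eqref{eq:B1}.} Let $\chi_y=\chi_0(y,\zeta(y))$. If $|\zeta|$ stays below $\pi/2$, then $\sigma$ jumps only on the graph of $\zeta$, since it has the same sign on both sides of $\{|s|=\pi/2\}$. By approximation and lower semicontinuity, $\int\chi_0\d|D\sigma|\le\int_\Sigma2\chi_y\mathfrak a$ in general. With \eqref{eq:pt} and \eqref{eq:out}, we get
\begin{equation}\label{eq:Df}
|Df|(\T)\le\int_\Sigma2\chi_y\mathfrak a+\int(1-\chi_0)\en(u)+o(1)\X .
\end{equation}
On a slice which is not inner,
\[
\int_I|\chi_0-\chi_y|\en(u)j\d s\le C\theta\int_I|s-\zeta|\en(u)\d s\le C\theta X+o_\eps .
\]
For irregular slices the last inequality is clear. For regular ones it holds because the energy of $U_\zeta$ concentrates at $\zeta$, while $\varphi$ and $\nabla_yu$ contribute at most $C(Y+T)$. So \eqref{eq:Df} becomes
\[
\mathcal L^0\le\int_\Sigma\Bigl[2\chi_y(\mathfrak a-1)+(1-\chi_y)\Bigl(\int_I\en(u)j\d s-2\Bigr)\Bigr]\d y+\int_{\Omega^c}\en(u)+o(1)\X .
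\]
Apply \eqref{eq:s3} and the second bound in \eqref{eq:int} to the first term in the square bracket, and \eqref{eq:s1} to the second. The integral over $\Sigma$ is then at most $\int_\Sigma\mathcal E+o(1)\X$. Finally, $\int_{\Omega^c}|\en^+(u)-\en(u)|$ and $\int_I\eps U'^2\mathcal P$ are $o_\eps\X$, by \eqref{eq:pt} and Lemmas \ref{lem:U} and \ref{lem:area}. This proves \eqref{eq:B1}.

\textbf{Step 3: proof of \eqref{eq:B2}.} For $t_0\le t\le1/t_0$, the differences $A_t-A_t^0$, $v_t-v_t^0$ and $\lambda_t-\lambda^0_t$ tend to zero uniformly, by \eqref{eq:Ft} and dominated convergence in $r$. With Lemma \ref{lem:area} and \eqref{eq:out}, this settles the last two terms of \eqref{eq:N}. It also settles the part of the first term outside $\Omega_1$.

On a slice of $\Omega_1$, apply \eqref{eq:weak} to both integrals in the second line of \eqref{eq:Q}. Since $F_t(0)=F^0_t(0)=0$, we find
\[
Q_t(a)=2F^0_t(a)j(y,a)+o_\eps(|a|+\bar\delta).
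\]
The contribution of this slice to the first term of $\mathcal N_t^0$ is $-\int_0^\zeta2F_t^0j\d a$. So the difference is $o_\eps(X+\bar\delta^2)$.

It remains to compare $R_t$ and $R_t^0$. On a slice of $\Omega_1$,
\[
\xi-\xi^0=\varphi-\int_0^\zeta(U'-U_0')(\cdot-a)\d a .
\]
By \eqref{eq:weak} and \eqref{eq:reg}, this has norm at most $C\sqrt{\eps X}$ in the dual of $H^1(I)$. Outside $\Omega_1$, the squared $L^2$ norm of $\xi-\xi^0$ is $o(1)\X$, by \eqref{eq:out}. Hence $\|\xi-\xi^0\|_{H^{-1}(\T)}=o(1)\sqrt\X$. As in Step 1 of Lemma \ref{lem:nonloc}, \eqref{eq:FF} gives $\|\rho_r-\rho_r^0\|\le C\eps^{1/4}r^{-7/8}\|\delta\|$. Therefore
\[
\|z_r-z_r^0\|\le o(1)(1+r^{-1/2})\sqrt\X\qquad\text{for }r\le1/t_0 .
\]
Together with \eqref{eq:n0}, these bounds give $|R_t-R_t^0|=o(1)\X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\eta>0$ be small. Choose $t_0$ so that $\mu_1=(1-t_0)\,\mu|_{[t_0,1/t_0]}$ satisfies $\int e^{-t/8}\d(\mu-\mu_1)\le\eta$. Put $J'=\int J_t\d\mu_1$. By \eqref{eq:Jt} and \eqref{eq:lim}, for small $\eps$,
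\[
0\le1-J'\le C\eta,\qquad\Bigl|C^*-\int c_t\d\mu_1\Bigr|\le C\eta .
\]
Lemma \ref{lem:dec}, \eqref{eq:n1}, \eqref{eq:bad} and $\mathcal L\ge-C\X$ then give
\[
\mathcal G\ge\int\bigl(J_t\mathcal L+\mathcal N_t-c_t|\Omega^c|\bigr)\d\mu_1-C\eta\X .
\]
Take $f$ from Proposition \ref{prop:B}, with $\eta$ replaced by $\eta/(1+\int(1+C_t)\d\mu_1)$. By the second identity of Lemma \ref{lem:dec} and Proposition \ref{prop:sharp},
\[
\mathcal G\ge\int\mathcal D_t(f)\d\mu_1-C\eta\X\ge c\int\delta^2-C\eta\X .
\]
The constants $c$ and $C$ do not depend on $\eta$, because $\mu_1$ gives mass at least $c$ to a fixed compact interval. Add a small fixed multiple of the inequality for $\mathcal G$ in Proposition \ref{prop:A}, and then fix $\eta$ small. For all $\eps$ below a threshold independent of $u$ and $L$, we obtain
\begin{equation}\label{eq:final}
\mathcal G\ge c\X .
\end{equation}

In particular $C^*$ is the least possible energy density, so it equals $C^*_\eps$ in the original units. Since $\X\ge\int\delta^2$, \eqref{eq:main} follows. For $d<3$ we use here that $u$ is invariant in the added directions. Comparing the stripes which attain $\delta(x)$ with their translates shows that their normal is within $C\delta(x)$ of $\R^d$.

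If $\mathcal G=0$, then $\X=0$ by \eqref{eq:final}. So $\delta\equiv0$, and $\bar u=U_0(\nu\cdot x+a)$ for a single pair $(\nu,a)$. The phase of Lemma \ref{lem:phase} is then $\nu\cdot x+a$, and $O$ is empty. Almost every slice is regular, with $\zeta=Y=0$. Hence $u=U(\nu\cdot x+a)$. The converse holds by isotropy. If $L=2h_\eps|n|$ in the original units, the direction $\nu=n/|n|$ is compatible with the box, so the value $C^*_\eps$ is attained.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The kernel $K=(|\zeta|+1)^{-p}$ is integrable and is a completely monotone function of $|\zeta|^2$. Put $u=2v-1$. Up to the additive constant $-\frac12\int_{\R^d}K$, the functional \eqref{E:DR} equals $\mathcal F_{J/2,L,3\eps}(u)$ with
\[
V=[-1,1],\qquad W=\tfrac98(1-u^2)^2,\qquad m(|k|^2)=\hat K(k),\qquad\kappa=\int_{\R^d}K .
\]
The hypothesis on $J$ says that $J/2<J_c$, so Theorem \ref{thm:main} applies.

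To see that the range of $J$ is optimal, use the inequality $|a-b|^2\le|(3a^2-2a^3)-(3b^2-2b^3)|$ on $[0,1]$, as in \cite{DKR}. It bounds the nonlocal term of \eqref{E:DR} by $\int_{\R^d}|\zeta_1|K$ times the Modica--Mortola term. So \eqref{E:DR} is nonnegative for $J\ge\int_{\R^d}|\zeta_1|K$, and it vanishes on the constants $0$ and $1$.
\end{proof}

\end{document}
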